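\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cL{{\mathcal L}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cS{{\mathcal S}}
\def\cX{{\mathcal X}}
\def\cY{{\mathcal Y}}
\def\fa{{\mathfrak a}}
\def\fh{{\mathfrak h}}
\def\fm{{\mathfrak m}}
\def\sW{{\mathsf W}}
\def\ep{{\epsilon}}
\def\Ac{{A_{\rm con}}}
\def\Bc{{B_{\rm con}}}
\def\uEnd{{\underline{\rm End}}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
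\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}

\title{Stable equivalence of contraction algebras and singularity of three-dimensional flopping contraction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The singularity underlying a flopping contraction of a smooth 3-fold is known to be determined by the derived category of its contraction algebra. We prove that it is already determined by the contraction algebra up to stable equivalence of Morita type. We also show by an example that a triangle equivalence of the stable module categories is not enough.
\end{abstract}

\section{Introduction}

Donovan and Wemyss \cite{DW} attached to a flopping contraction of a smooth complex 3-fold a finite dimensional algebra, the \emph{contraction algebra}, and conjectured that it determines the completed local ring of the singular point. Hua \cite{Hua} proved this for the contraction algebra equipped with the $\ZZ/2$-graded $A_\infty$-structure of \cite{HT}, taken up to Morita equivalence. The $A_\infty$-structure was later removed by Jasso, Keller and Muro \cite{JKM}, building on work of Hua--Keller \cite{HK} and August \cite{Aug}. A second proof is given in \cite{KLW}, and the result underlies the classification of flops in \cite{BW}.

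To state it, let $X\to Y$ and $X'\to Y'$ be flopping contractions of smooth quasi-projective 3-folds. Let $R$ and $R'$ be the completed local rings at isolated singular points $p\in Y$ and $p'\in Y'$, and let $\Ac$ and $\Bc$ be the contraction algebras. The exceptional curves may be reducible. All isomorphisms and functors are $\CC$-linear unless we say otherwise.

\begin{theorem}[\cite{JKM}]\label{known}
$R\cong R'$ if and only if $\Ac$ and $\Bc$ are derived equivalent.
\end{theorem}

Contraction algebras are symmetric, so the stable module category $\underline{\rm mod}\,\Ac$ is the quotient of $\mathrm D^b({\rm mod}\,\Ac)$ by the perfect complexes. We ask whether this quotient, in which $\Ac$ itself has become zero, still determines $R$. Following Brou\'e, two algebras $A$ and $B$ are \emph{stably equivalent of Morita type} if there are finite dimensional bimodules ${}_BM_A$ and ${}_AM'_B$, projective on either side, such that $M\otimes_AM'\cong B$ and $M'\otimes_BM\cong A$ up to projective bimodule summands. Derived equivalent symmetric algebras are stably equivalent of Morita type \cite{Ric}. However, a stable equivalence of Morita type need not come from a derived equivalence, even for local symmetric algebras \cite{Dug}. Our main result is the following.

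\begin{theorem}\label{main}
$R\cong R'$ if and only if $\Ac$ and $\Bc$ are stably equivalent of Morita type.
\end{theorem}

One would like to drop the bimodule and assume only that the stable categories are equivalent. That statement is false.

\begin{theorem}\label{counter}
Let $a_1\in\CC$ be transcendental and put $a_i=i$ for $2\le i\le25$. The singularities
\[
uv=\prod_{i=1}^{25}(y-a_ix)\qquad\text{and}\qquad uv=(y-a_1x-x^{22})\prod_{i=2}^{25}(y-a_ix)
\]
have different Tjurina numbers. They admit small resolutions whose contraction algebras have triangle equivalent stable module categories.
\end{theorem}

The proof of Theorem \ref{main} has three steps, and does not use Theorem \ref{known} to recover $R$. First we show that the \emph{centre of the versal deformation} of $\Ac$ is the ring of functions on the singular locus of a deformation of $Y$, and that it determines $R$. Next we lift a stable equivalence of Morita type to the versal deformations. These are symmetric orders with semisimple generic fibre, so, as for blocks of finite groups, we get an isometry between the lattices of virtual characters orthogonal to the projectives. If it extends to a signed bijection of irreducible characters, then Brou\'e's argument for perfect isometries \cite{Bro} identifies the centres. Finally we prove, using root systems, that the isometry does extend, except possibly for some singularities of type $T_{p,q,r}$. These are determined by the lattice itself.

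The deformation of $\Ac$ to a semisimple algebra goes back to Hua and Toda \cite{HT}. For an irreducible curve, Karmazyn and Pan \cite{KP} recently proved that $\Ac$ is unobstructed and that its centre is flat in deformations of the flop. Section \ref{sec:def} overlaps with their work, but we need reducible curves and we argue differently. In type $A$ our lattice is the lattice of integer flows of a graph, and Proposition \ref{rigid} is an analogue of the Torelli theorems of Caporaso--Viviani \cite{CV} and Su--Wagner \cite{SW}.

Section \ref{sec:def} treats the versal deformation and its centre, and Section \ref{sec:lattice} the lattice. Theorem \ref{main} is proved in Section \ref{sec:proof}. Section \ref{sec:counter} contains the proof of Theorem \ref{counter} and can be read on its own.

\section{Contraction algebra and its versal deformation}\label{sec:def}

\subsection{Contraction algebra}

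Let $f:X\to Y$ be as above, and let $C_1,\dots,C_n$ be the reduced components of $f^{-1}(p)$. By \cite{Re}, $R=S/(W)$ is a compound Du Val singularity, where $S=\CC[[x_1,\dots,x_4]]$. On $\hat X=X\times_Y\Spec R$ take line bundles $\cL_i$ with $\deg_{C_j}\cL_i=\delta_{ij}$. Let
\begin{equation}\label{ext}
0\to\cL_i^{-1}\to\cN_i\to\cO^{\oplus r_i}\to0
\end{equation}
be the extension given by minimal generators of $H^1(\cL_i^{-1})$. Put $N=\bigoplus_if_*\cN_i$ and $\Lambda=\End_R(R\oplus N)$, and let $e\in\Lambda$ be the projection to $R$. The contraction algebra is
\[
A=\Ac=\Lambda/\Lambda e\Lambda=\uEnd_R(N).
\]
It is basic, with primitive idempotents $e_1,\dots,e_n$. The module $N$ is maximal Cohen--Macaulay, so it is given by a matrix factorization of $W$, and $\Ext^1_R(N,N)=0$. The algebra $\Lambda$ is a noncommutative crepant resolution of $R$ (see \cite{VdB04} and \cite[Section 2]{Hua}).

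\subsection{The geometric family}\label{subsec:family}

Choose an analytic function $t$ vanishing at $p$ for which the surface $\{t=0\}$ has minimal Milnor number. By \cite{Re}, this surface is Du Val, say with root system $\Delta$ and Cartan algebra $\fh$. Its preimage $X_0\subset X$ is obtained from the minimal resolution by contracting the curves in a set $J$ of simple roots. The other simple roots correspond to $C_1,\dots,C_n$. Let $\Delta_J$ and $\sW_J$ be the root system and Weyl group generated by $J$, and let $H$ be the affine space $\fh/\sW_J$.

We use the following description (\cite{Pin}, \cite[Theorem 1]{KM}). The pull-back to $H$ of the semiuniversal deformation of the Du Val singularity is a hypersurface $F_\Delta(x_1,x_2,x_3;h)=0$. It has a simultaneous partial resolution, which is a versal deformation of $X_0$. The singular points of the surface over $h\in\fh$ correspond to the irreducible components $\Delta'$ of the system of roots vanishing at $h$. Near such a point, the family is the product of a smooth germ and the family attached to $(\Delta',\Delta'\cap\Delta_J)$. The germ of $f$ is the pull-back along an arc $\mu:(\CC,0)\to(H,0)$. So we may take $x_4=t$ and $W=F_\Delta(x_1,x_2,x_3;\mu(t))$.

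The \emph{class} of a root is its image in $\ZZ\Delta/\ZZ\Delta_J=\ZZ^n$. Let $\Phi$ be the set of nonzero classes, and $\Phi^+$ the subset coming from positive roots. The roots of class $\beta$ are called the \emph{lifts} of $\beta$. Their product $p_\beta$ is a reduced function on $H$. We put
\[
n_\beta=\ord_t\,p_\beta(\mu(t))\ge1,\qquad \delta=\sum_{\beta\in\Phi^+}n_\beta .
\]
We call $n_\beta$ the \emph{multiplicity} of $\beta$. These numbers are the Gopakumar--Vafa invariants of $f$ \cite{BKL,NW}.

Fix $k\ge1$ with $t^{k+1}\in(W,\partial_xW)$, where $\partial_xW$ stands for the four partial derivatives. Let $D$ be the germ at $0$ of the space of polynomial maps $b:\CC\to H$ of degree at most $k$. We allow ourselves to enlarge $D$ by dummy parameters. Pulling back along $\mu_b=\mu+b$ gives a family $\cX\to\cY=\{F=0\}$ over $D$. Put
\[
O=\cO_{D,0},\quad P=O\{x_1,\dots,x_4\},\quad I=(F,\partial_xF,\partial_bF),\quad I_{\rm rel}=(F,\partial_xF).
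\]
The map $\cX\to D$ is smooth and $\cX\to\cY$ is small. Hence $I$ and $I_{\rm rel}$ both define the image $Z$ of the exceptional locus, which is finite over $D$.

The map $(t,b)\mapsto(\mu_b(t),\mu_b'(t))$ is a submersion. So for general $b$ the arc $\mu_b$ meets each divisor $p_\beta=0$ transversally, in $n_\beta$ general points. Then $Y_b$ has exactly $\delta$ singular points, all nodes, and $n_\beta$ of them lie under a curve of class $\beta$.

The bundles $\cL_i$ and the extensions \eqref{ext} lift to $\cX$, since the fibres of $\cX\to\cY$ have dimension at most one. The lifted bundles $\cN_i$ have globally generated duals and no higher direct images. So their direct images form a flat deformation of $N$, which is given by a matrix factorization of $F$. Let $\mathcal E$ be its $\ZZ/2$-graded endomorphism complex, and put $\cA=H^0(\mathcal E)$.

\begin{lemma}\label{order}
$\cA$ is a symmetric $O$-algebra, free of finite rank, with special fibre $A$. Its geometric generic fibre is semisimple with $\delta$ simple modules, of which $n_\beta$ have dimension vector $\beta$.
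\end{lemma}

\begin{proof}
The restriction of $\mathcal E$ to $b=0$ has no odd cohomology, because $\Ext^1_R(N,N)=0$. Hence $H^1(\mathcal E)=0$, and $\cA$ is flat over $O$ and commutes with base change. It is killed by $I$, so it is finite over $O$.

The supertrace identifies $\mathcal E$ with $\Hom_P(\mathcal E,P)$. As $\cA$ is a Cohen--Macaulay $P$-module of codimension four, this gives bimodule isomorphisms $\cA\cong\Ext^4_P(\cA,P)\cong\Hom_O(\cA,O)$.

Near a $(-1,-1)$-curve of class $\beta$, the bundle $\cN_i$ is a sum of trivial bundles and $\beta_i$ copies of $\cO(-1)$. The direct image of $\cO(-1)$ has stable endomorphism ring $\CC$. So each node contributes one matrix algebra, whose simple module has dimension vector $\beta$.
\end{proof}

\subsection{Versality}

Let $\CC[\ep]$ be the dual numbers. For $g\in S$, the matrix factorization of $N$ lifts to one of $W+\ep g$ exactly when multiplication by $g$ is null-homotopic. So $N$ lifts to $R_\ep=S[\ep]/(W+\ep g)$ if and only if $g$ maps to zero in $A$.

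\begin{lemma}\label{kernel}
If $g$ maps to zero in $A$, then modulo $(W,\partial_xW)$ it is a $\CC$-linear combination of the derivatives $\partial_bF|_{b=0}$.
\end{lemma}

\begin{proof}
Let $N_\ep$ be a lift of $N$. Let $U$ and $U_\ep$ be the punctured spectra of $R$ and $R_\ep$. The ample bundle $\cL=\det\bigoplus_i\cN_i^*$ lifts over $U_\ep$ to $\cL_\ep=\det N_\ep^*$.

For globally generated bundles $V,V'$ on $\hat X$, the map $H^0(V)\otimes H^0(V')\to H^0(V\otimes V')$ is onto. Indeed, write $V=\cO^m/K$ with $H^1(K)=0$. Then $K\otimes V'$ is a quotient of a sum of copies of $K$, so its $H^1$ vanishes too. It follows that $H^0(U,\cL^j)=H^0(\hat X,\cL^j)$ is generated by products of determinants of elements of $N^*$. These lift to $U_\ep$. So $X_\ep={\rm Proj}\bigoplus_jH^0(U_\ep,\cL_\ep^j)$ is a flat deformation of $\hat X$, with ring of global functions $R_\ep$.

View $X_\ep$ as a deformation of $X_0$ over $\CC[\ep][[t]]$. By versality it is induced by a formal arc $\mu+\ep\nu$. Hence $g$ is congruent modulo $(W,\partial_xW)$ to the derivative of $F_\Delta$ in the direction $\nu$. The terms of $\nu$ of degree greater than $k$ do not contribute.
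\end{proof}

\begin{prop}\label{versal}
The Kodaira--Spencer map $T_0D\to HH^2(A,A)$ of $\cA$ is surjective. Hence the completion of $\cA$ is a versal deformation of $A$.
\end{prop}

\begin{proof}
We use continuous Hochschild (co)homology. The algebra $\Lambda$ is bimodule 3-Calabi--Yau \cite{Gin}, so there are $R$-linear isomorphisms $HH^i(\Lambda,-)\cong HH_{3-i}(\Lambda,-)$ \cite{VdB98}.

Put $K=\Lambda e\Lambda$. The kernel of $\Lambda e\otimes_Re\Lambda\to K$ is that of $N\otimes_RN^*\to\End_R(N)$. This kernel is $\underline{\Hom}_R(N,\Omega N)\cong\Ext^1_R(N,N)=0$. So the complex $K^\bullet=\Lambda e\otimes^L_Re\Lambda$ has $H^0=K$, and its other cohomology has finite length. Also $HH_*(\Lambda,K^\bullet)=HH_*(R,R)$. Therefore $HH_0(\Lambda,K)=R$, and $HH_1(\Lambda,K)$ is the quotient of $\Omega^1_R$ by a submodule of finite length. Since $\Omega^1_R=R^4/R\,dW$ has depth two, we get
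\[
HH^2(\Lambda,K)\cong\Omega^1_R,\qquad HH^3(\Lambda,K)\cong R.
\]
The modules $HH^i(\Lambda,A)$ have finite length. So the long exact sequence yields
\[
0\to\Omega^1_R\to HH^2(\Lambda,\Lambda)\to HH^2(\Lambda,A)\to0,
\]
and this sequence splits, again because $\Omega^1_R$ has depth two.

Let $A_\ep$ be a first order deformation of $A$. Its class in $HH^2(\Lambda,A)$ lifts to a torsion class in $HH^2(\Lambda,\Lambda)$. This gives a deformation $\Lambda_\ep$ with a surjection onto $A_\ep$. Lift $e$ to an idempotent of $\Lambda_\ep$, which necessarily maps to zero in $A_\ep$.

The commutator of $R_\ep=e\Lambda_\ep e$ is a biderivation of $R$ which depends $R$-linearly on the class. It is therefore torsion, hence zero. Thus $R_\ep$ is commutative, and $\Lambda_\ep e=R_\ep\oplus N_\ep$ for a lift $N_\ep$ of $N$. By the five lemma, $\Lambda_\ep=\End_{R_\ep}(R_\ep\oplus N_\ep)$.

By Lemma \ref{kernel}, $R_\ep$ is induced from $\cY$ by a tangent vector of $D$. The lift $N_\ep$ is unique because $\Ext^1_R(N,N)=0$. So $\uEnd(N_\ep)$ is induced from $\cA$. It surjects onto $A_\ep$ and has the same dimension, so it equals $A_\ep$. The last assertion follows because $D$ is smooth.
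\end{proof}

\subsection{The centre}

\begin{prop}\label{centre}
The map $P/I\to Z(\cA)$ is an isomorphism. This algebra is reduced and free of rank $\delta$ over $O$.
\end{prop}

\begin{proof}
By Lemma \ref{kernel}, $P/I\to\cA$ is injective modulo $\fm_O$. Since $\cA$ is free, it identifies $P/I$ with a free direct summand. The general fibre of $P/I$ consists of $\delta$ reduced points. So $P/I$ is reduced, and it is a saturated submodule of $Z(\cA)$ of full rank.
\end{proof}

Put $I^{(2)}=\{G\in I:\partial_xG\subset I\}$. Since $Z$ is reduced and generically \'etale over $D$, this is the symbolic square of $I$.

\begin{lemma}\label{square}
$I^{(2)}=(F)+I\cdot(\partial_xF)$.
\end{lemma}

\begin{proof}
The inclusion $\supset$ is clear. We first show $I^{(2)}\subset I_{\rm rel}$.

The algebra $Q=P/(\partial_xF)$ is a finite flat complete intersection over $O$, so it has a perfect invariant $O$-bilinear form. The submodule $IQ$ is a direct summand by Proposition \ref{centre}, and $IQ/FQ$ is torsion. Hence the annihilator of $F$, which is $(FQ)^\perp=(IQ)^\perp$, is a direct summand, and so $FQ$ is free. Thus $P/I_{\rm rel}=Q/FQ$ has projective dimension at most one over $O$. It therefore suffices to check the inclusion outside a subset of codimension two in $D$.

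By the submersion property, we may then assume that the point of $Z$ has $\Delta'$ of type $A_1$ or $A_2$, and that $\mu_b'(t)$ is general in the second case. This leaves three local models, in which $\sigma$ and the $\sigma_i$ are functions of $(t,b)$.

\emph{Type $(A_1,\emptyset)$.} Here $F=uv+w^2-\sigma^2$ and $I=(u,v,w,\sigma)$. So $I^{(2)}=I^2\subset(u,v,w,\sigma^2)\subset I_{\rm rel}$.

\emph{Type $(A_2,A_1)$.} Here $F=uv+w(w^2+\sigma_1w+\sigma_2)$, and $\partial_t\sigma_2$ is a unit. So $I_{\rm rel}=(u,v,w,\sigma_2)=I$.

\emph{Type $(A_2,\emptyset)$.} Here $F=uv+y_1y_2y_3$ with $y_i=w-\sigma_i$, and the $\partial_t\sigma_i$ take distinct values. We have $I=(u,v,y_1y_2,y_1y_3,y_2y_3)$ and $I^{(2)}=I^2+(y_1y_2y_3)$. Modulo $I_{\rm rel}$, the elements $u,v,y_1y_2y_3$ vanish, and the equations $\partial_wF=\partial_tF=0$ make the three products $y_iy_j$ unit multiples of each other. So $I^2$ vanishes as well.

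Now let $G\in I^{(2)}$ and write $G=aF+\sum_i\xi_i\partial_{x_i}F$. Differentiating gives $\sum_i\xi_i\partial_{x_i}\partial_{x_j}F\in I$ for all $j$. The Hessian is invertible at the general points of $Z$, and $I$ is radical. So all $\xi_i$ lie in $I$.
\end{proof}

The ideal $I^{(2)}$ is the kernel of a $P$-linear map $I\to(P/I)^4$. So these statements survive completion. \emph{From now on $O$, $P$ and $\cA$ denote the completions.} The next proof is an open orbit argument in the spirit of Mather and Yau \cite{MY}.

\begin{prop}\label{reconstruct}
Let $\cA$ and $\cB$ be the families attached to two flopping contractions, and suppose that their bases have been identified. If $Z(\cA)\cong Z(\cB)$ as $O$-algebras, then $R\cong R'$.
\end{prop}

\begin{proof}
The isomorphism $P/I\cong P/I'$ lifts to an $O$-automorphism of $P$, so we may assume $I=I'$. Let $\mathfrak i$ and $\mathfrak j$ be the images of $I$ and $I^{(2)}$ in $S$. By Lemma \ref{square},
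\[
\mathfrak i^2\subset\mathfrak j=(W)+\mathfrak i\cdot(\partial_xW)=(W')+\mathfrak i\cdot(\partial_xW').
\]
Work modulo a high power of $\fm_S$. For $u\in S$ and $\eta\in\mathfrak i^{\oplus4}$, the series $u\,W(x+\eta)$ lies in $\mathfrak j$. The resulting map to $\mathfrak j$ has surjective differential at $(u,\eta)=(1,0)$. So the contact orbit of $W$ contains a dense open subset of $\mathfrak j$. The same holds for $W'$, so the two orbits meet. Finite determinacy gives $R\cong R'$.
\end{proof}

\section{The relation lattice}\label{sec:lattice}

Give $\ZZ^\delta$ the orthonormal basis indexed by the simple modules of Lemma \ref{order}. Let $\pi:\ZZ^\delta\to\ZZ^n$ send a module to its dimension vector. The \emph{relation lattice} of $f$ is $L=\ker\pi$. For $\beta\in\Phi$, let $E_\beta$ be the set of the $n_\beta$ signed basis vectors with image $\beta$.

\subsection{Restricted roots}

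A \emph{triple} is an unordered triple $\{\alpha,\beta,\gamma\}$ in $\Phi$, repetitions allowed, with sum zero. We use two facts from \cite{ABS,Kos}: the group $\sW_J$ is transitive on the lifts of each element of $\Phi$, and every triple has lifts with sum zero. In particular one of the three lifts can be prescribed.

Roots have squared length $2$. We identify $\ZZ^n\otimes\mathbb R$ with $\Delta_J^\perp$, so that a class is the average of its lifts. Then
\begin{equation}\label{neighbour}
\text{if $(\alpha,\xi)\ne0$ and $\xi\ne\pm\alpha$, then $\alpha$ lies in a triple with $\xi$ or with $-\xi$.}
\end{equation}

\begin{lemma}\label{mult}
Let $\alpha\in\Phi$.
\begin{enumerate}
\item[(1)] If $2\alpha\in\Phi$, then $n_\alpha\ge4$.
\item[(2)] If $\xi,\xi+\alpha,\dots,\xi+k\alpha\in\Phi$ with $k\le3$, then $n_\alpha\ge k$.
\end{enumerate}
\end{lemma}

\begin{proof}
The number $n_\alpha$ is at least the multiplicity of $p_\alpha$ at $0\in H$. As $p_\alpha$ is weighted homogeneous, $n_\alpha$ is also at least its multiplicity at the image of any $h\in\fh$. Near that point, $H$ is the quotient of $\fh$ by the reflections in the roots of $\Delta_J$ vanishing at $h$.

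(1) Choose lifts $a,a'$ of $\alpha$ with $(a,a')=-1$. Being distinct and $\sW_J$-conjugate, they are separated by some $\rho\in\Delta_J$, with $(\rho,a)=1=-(\rho,a')$. Replacing $a$ by $a-\rho$ raises $(a,a')$ by one. Three such steps give $a-a'=\rho_1+\rho_2+\rho_3$ with $(\rho_i,a')=-1$. Pairing with $a$ gives $(\rho_i,a)=1$, and pairing with the $\rho_i$ then shows that they are orthogonal. So $a',\rho_1,\rho_2,\rho_3$ generate a system $D_4$. At a general point of their common kernel, eight lifts of $\alpha$ vanish. The stabilizer of this point is $(\ZZ/2)^3$, whose invariants are generated in degree at most two. So the multiplicity is at least four.

(2) By (1) we may assume that lifts of $\alpha$ have nonnegative inner products. Choose a lift $x$ of $\xi$ and lifts $a_1,\dots,a_k$ of $\alpha$ such that each $x+a_1+\dots+a_j$ is a root. Then $(x+a_1+\dots+a_{j-1},a_j)=-1$, which forces the $a_j$ to be orthogonal. As $k\le3$, the only roots in their span are the $\pm a_j$. So $p_\alpha$ has multiplicity $k$ at a general point of their common kernel.
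\end{proof}

Lift $\mu$ to a Puiseux arc $h(t)$ in $\fh$, and define the \emph{order} of a root $a$ as $\ord_ta(h(t))$. Then $n_\beta$ is the sum of the orders of the lifts of $\beta$.

\begin{lemma}\label{orders}
Put $\ell=2,3,4,6$ for $\Delta=D_m,E_6,E_7,E_8$ respectively. Then every root has order at least $1/\ell$. Consequently, if $n=1$ and $3\in\Phi$, then $n_1\ge5$.
\end{lemma}

\begin{proof}
It suffices to show that each basic invariant of degree $d$ has order at least $d/\ell$. By the choice of $t$, all nearby hyperplane sections through $p$ have type $\Delta$.

In type $D_m$ the equation is $z^2=xy^2+2\varepsilon y-(x^{m-1}+\varepsilon_2x^{m-2}+\dots+\varepsilon_{2m-2})$. Here and below $\varepsilon_d$ has degree $d$, and $\varepsilon$ has degree $m$. Let $k$ be the multiplicity of $x^m+\varepsilon_2x^{m-1}+\dots+\varepsilon_{2m-2}x+\varepsilon^2$ as a series in $(x,t)$. Completing the square in $y$ shows that a general section $t=cx$ has Milnor number at most $k$. So $k=m$, which is the claim.

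In type $E$ the equation is $z^2=x^3+g_1x+g_0$, where
\[
\begin{array}{lll}
E_6:&g_1=\varepsilon_2y^2+\varepsilon_5y+\varepsilon_8,&g_0=y^4+\varepsilon_6y^2+\varepsilon_9y+\varepsilon_{12},\\
E_7:&g_1=y^3+\varepsilon_8y+\varepsilon_{12},&g_0=\varepsilon_2y^4+\varepsilon_6y^3+\varepsilon_{10}y^2+\varepsilon_{14}y+\varepsilon_{18},\\
E_8:&g_1=\varepsilon_2y^3+\varepsilon_8y^2+\varepsilon_{14}y+\varepsilon_{20},&g_0=y^5+\varepsilon_{12}y^3+\varepsilon_{18}y^2+\varepsilon_{24}y+\varepsilon_{30}.
\end{array}
\]
Since the sections $t=cy$ have type $\Delta$, the multiplicities of $(g_1,g_0)$ in $(y,t)$ are at least $(3,4)$, $(3,5)$, $(4,5)$ respectively. This gives the claim coefficient by coefficient.

If $n=1$ and $3\in\Phi$, then $\Delta$ has type $E$, and $J$ omits one node, whose coefficient in the highest root is at least three. The number of roots of class $1$ is $18$ for $E_6$, is $24$ or $30$ for $E_7$, and is one of $30,40,42,48,54,56$ for $E_8$. Dividing by $\ell$ gives $n_1\ge5$.
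\end{proof}

The vectors of squared length two in $L$ are the differences of two elements of one set $E_\beta$. We call them \emph{pairs}. They form the root system $\bigoplus_{\beta\in\Phi^+}A_{n_\beta-1}$. The vectors of squared length three are called \emph{triangles}. A triangle is a sum of three signed basis vectors whose classes form a triple. By Lemma \ref{mult}(1), there is a triangle over every triple.

Every element of $\Phi^+$ other than the basis vectors of $\ZZ^n$ is a sum of two elements of $\Phi^+$. So pairs and triangles generate $L$. A linear form $\omega$ on $L$ which kills the pairs has a well-defined value $\omega(T)$ on each triple $T$.

\begin{lemma}\label{cone}
Let $\omega$ be such a form.
\begin{enumerate}
\item[(1)] Let $T=\{\alpha,\beta,\gamma\}$ and $T'=\{\alpha,\xi,-\xi-\alpha\}$ be distinct triples. After possibly replacing $\xi$ by $-\xi-\alpha$, we have $\xi-\beta\in\Phi$ and
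\begin{equation}\label{coneeq}
\omega(T)-\omega(T')=\omega\{\gamma,\xi+\alpha,\beta-\xi\}+\omega\{\beta,\xi-\beta,-\xi\}.
\end{equation}
If $2\alpha\notin\Phi$, the triples on the right avoid $\pm\alpha$ unless $\xi-\beta=\pm\alpha$. If $n_\alpha=1$, they always avoid $\pm\alpha$.
\item[(2)] If $\omega\ne0$, the members of the triples with $\omega(T)\ne0$ generate $\ZZ^n$.
\item[(3)] Every $\alpha\in\Phi$ lies in a triple, unless $\Phi=\{\pm\alpha\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose lifts $a,b,x$ of $\alpha,\beta,\xi$ with $(a,b)=(a,x)=-1$. Then $(x,b)+(-x-a,b)=1$, so we may assume $(x,b)>0$. As $\xi\ne\beta$, we get $\xi-\beta\in\Phi$. Extend $\omega$ to $\mathbb Q^\delta$. Its value on a signed basis vector is an odd function of the class, which gives \eqref{coneeq}. If $2\alpha\notin\Phi$, then the other members of a triple through $\alpha$ differ from $\pm\alpha$. Finally, $\xi-\beta=\pm\alpha$ implies $n_\alpha\ge2$ by Lemma \ref{mult}(2).

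(2) Let $\Gamma\subset\ZZ^n$ be a proper subgroup. Consider the set of roots orthogonal to every root with class outside $\Gamma$. It is stable under all reflections, so it is empty because $\Delta$ is irreducible. Hence each $\alpha\in\Phi\cap\Gamma$ lies in a triple with some $\xi\notin\Gamma$. Suppose that $\Gamma$ contains all triples on which $\omega\ne0$, and let $T$ be one of them. With this $\xi$, the other three terms of \eqref{coneeq} vanish, a contradiction.

(3) Apply the same observation to $\Gamma=\ZZ\alpha$. If $\ZZ\alpha=\ZZ^n$, use instead that $\Phi=\{\pm\alpha,\dots,\pm k\alpha\}$ for some $k$.
\end{proof}

\subsection{Isometries}

\begin{definition}
We call $f$ \emph{exceptional} if $\ZZ^n$ has a basis as in one of the following cases.
\begin{enumerate}
\item[(E1)] The basis is $\alpha$, with $\Phi=\pm\{\alpha,2\alpha\}$ and $n_\alpha=4$.
\item[(E2)] The basis is $\alpha,\beta$, with $\Phi=\pm\{\alpha,\beta,\alpha+\beta,\alpha-\beta\}$ and $n_\alpha=n_\beta=2$.
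\item[(E3)] The basis is $\alpha,\beta,\gamma$, with $\Phi=\pm\{\alpha,\beta,\gamma,\alpha+\beta+\gamma,\alpha+\beta,\alpha+\gamma,\beta+\gamma\}$, and the first four classes have multiplicity one.
\end{enumerate}
\end{definition}

\begin{prop}\label{rigid}
Let $\phi:L\to L'$ be a bijective isometry between the relation lattices of $f$ and $f'$. If $f$ is not exceptional, then $\phi$ is the restriction of a signed permutation $\ZZ^\delta\to\ZZ^{\delta'}$.
\end{prop}

\begin{proof}
By Lemma \ref{cone}(3), either $L=0$ and $\delta=\delta'=1$, or no coordinate vanishes identically on $L$ or $L'$. Assume the latter. Say that signed basis vectors $a\in\ZZ^\delta$ and $a'\in\ZZ^{\delta'}$ are \emph{matched} if $a\cdot v=a'\cdot\phi(v)$ for all $v\in L$. We show that every $a'$ is matched.

\medskip\noindent\emph{Step 1: multiplicity at least three.}
The isometry $\phi$ respects the root systems of pairs. So for each $\alpha$ with $n_\alpha\ge2$ there are $\alpha'\in\Phi'$ and a bijection $a\mapsto a'$ from $E_\alpha$ to $E_{\alpha'}$ with $\phi(a_1-a_2)=a_1'-a_2'$. The form
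\[
\omega_\alpha(v)=a'\cdot\phi(v)-a\cdot v
\]
does not depend on $a\in E_\alpha$, and it kills the pairs. If it is zero, each $a$ is matched with $a'$.

For a triangle $v$, the vectors $(a'\cdot\phi(v))_a$ and $(a\cdot v)_a$ differ by $\omega_\alpha(v)(1,\dots,1)$. Up to order and sign, each of them is $0$, $(1,0,\dots,0)$ or $(1,1,0,\dots,0)$. The last shape requires $n_\alpha\ge4$, by Lemma \ref{mult}(1) for $f$ and $f'$. So $\omega_\alpha(T)\ne0$ is possible in only two cases: $n_\alpha=4$ and $T=\pm\{\alpha,\alpha,-2\alpha\}$, or $n_\alpha=2$ and $T$ contains $\pm\alpha$. In the first case, Lemmas \ref{cone}(2) and \ref{orders} show that $f$ is of type (E1). Hence all classes of multiplicity at least three are matched.

\medskip\noindent\emph{Step 2: multiplicity two.}
Let $E_\alpha=\{a_1,a_2\}$. On triples through $\alpha$, the form $\omega_\alpha$ takes values in $\{0,-1\}$. Replacing $(\alpha',a_1',a_2')$ by $(-\alpha',-a_2',-a_1')$ exchanges these two values. So $\alpha$ is matched unless both values occur, in which case we call $\alpha$ \emph{bad}.

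Let $\alpha$ be bad, and let $T,T'$ be triples through $\alpha$ with $\omega_\alpha(T)=0$ and $\omega_\alpha(T')=-1$. Lemma \ref{cone}(1) shows that
\[
T=\{\alpha,\beta,-\alpha-\beta\},\qquad T'=\{\alpha,-\beta,\beta-\alpha\}
\]
for some $\beta$. A third triple through $\alpha$ would be related in the same way to $T$ or $T'$. This would give $n_\alpha\ge3$ by Lemma \ref{mult}(2). So there are exactly two triples through $\alpha$, and $\alpha,\beta$ generate $\ZZ^n$ by Lemma \ref{cone}(2). Also $n_\beta\ge2$ by Lemma \ref{mult}(2).

We claim that $\beta$ is bad. Otherwise $b\in E_\beta$ is matched with some $b'$. Choose triangles $v=a_1+b+c$ and $w=a_1-b+d$ over $T$ and $T'$. They are orthogonal. Their images have the form $a_1'+b'+c'$ and $-a_2'-b'+d'$, where $b',c',d'$ do not have class $\pm\alpha'$. Orthogonality gives $c'=d'$. Adding the two images then gives $2c'\in L'$, which is absurd.

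So there are also exactly two triples through $\beta$. If $n=1$, then $\Phi=\pm\{1,\dots,k\}$ with $|\alpha|+|\beta|\le k$, which contradicts $2\alpha,2\beta\notin\Phi$. Thus $\alpha,\beta$ is a basis, and \eqref{neighbour} shows that $f$ is of type (E2). Hence no class is bad.

\medskip\noindent\emph{Step 3: multiplicity one.}
Let $a'$ have a class of multiplicity one in $\Phi'$, and put $\omega(v)=a'\cdot\phi(v)$. This form kills the pairs and takes values $0,\pm1$ on triples. Let $\cS\ne\emptyset$ be the set of triples with $\omega=1$.

By Lemma \ref{mult}(2) for $f'$, two triangles through $a'$ never contain opposite basis vectors. So any two triangles over members of $\cS$ have positive inner product. It follows that any two members of $\cS$, equal or not, have a common class of multiplicity one. Indeed, otherwise Lemma \ref{mult}(1) would let us choose triangles over them with no signed basis vector in common. Note also that distinct triples have at most one class in common.

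Suppose that a class $\alpha$ of multiplicity one lies in all members of $\cS$. By Lemma \ref{cone}(1), $\omega=1$ on every triple through $\alpha$. So $a'$ is matched with the element of $E_\alpha$.

Suppose that there is no such class. Choose two members of $\cS$, and a third which avoids their common class. They have the form
\[
T_1=\{\alpha,\beta,-\alpha-\beta\},\quad T_2=\{\alpha,\gamma,-\alpha-\gamma\},\quad T_3=\{\beta,\gamma,-\beta-\gamma\},
\]
with $\alpha,\beta,\gamma$ distinct and of multiplicity one. We will show that $f$ is of type (E3). We repeatedly use Lemma \ref{mult}(2) in the following form: if $n_\alpha=1$ and $\xi,\xi+\alpha\in\Phi$, then $\xi-\alpha\notin\Phi$. In particular $\gamma-\beta\notin\Phi$. So Lemma \ref{cone}(1) for $T_1,T_2$ gives $\eta=-\alpha-\beta-\gamma\in\Phi$.

First, $\cS=\{T_1,T_2,T_3\}$. A further member meets each $T_i$ in exactly one class. If it contains $\alpha$, then it contains $-\beta-\gamma$, so that both $-\beta-\gamma\pm\alpha$ lie in $\Phi$, which is impossible. Likewise it contains neither $\beta$ nor $\gamma$. So it consists of the last entries of the $T_i$. But these have sum $2\eta\ne0$.

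By Lemma \ref{cone}(2), $\alpha,\beta,\gamma$ generate $\ZZ^n$. The sum of any two of $\alpha,\beta,\gamma,\eta$ lies in $\Phi$, and their difference does not lie in $\Phi\cup\{0\}$. So their lifts have nonpositive inner products, not all zero. Thus these four vectors have pairwise negative inner products, and they span a space of dimension at least three. So $\alpha,\beta,\gamma$ is a basis.

Next, let $\{\alpha,\xi,-\xi-\alpha\}$ be a triple other than $T_1,T_2$, and apply \eqref{coneeq} with $T=T_1$. One of the triples on the right lies in $\cS$. It avoids $\alpha$, so it is $T_3$. The first one contains $-\alpha-\beta$, so $T_3=\{\beta,\xi-\beta,-\xi\}$. Since $\alpha-\gamma\notin\Phi$, we get $\xi=\beta+\gamma$. The same argument determines the triples through $\beta$ and $\gamma$. By \eqref{neighbour}, $\Phi$ is as in (E3).

It remains to prove $n_\eta=1$. Fix one basis vector for each of the seven positive classes. Using these, form triangles $v_i$ over $T_i$ and a triangle $w$ over $\{\eta,\gamma,\alpha+\beta\}$. Since $v_i\cdot v_j=1$ for $i\ne j$, the three vectors $\phi(v_i)-a'$ have disjoint supports. The support of $\phi(w)$ meets each of them, because $\omega(w)=0$ and $w\cdot v_i\ne0$. If $n_\eta\ge2$, then $\eta$ is matched by Steps 1 and 2. This gives a fourth nonzero coordinate of the triangle $\phi(w)$, which is absurd. So $f$ is of type (E3), contrary to the hypothesis.

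\medskip\noindent\emph{Step 4: conclusion.}
Let $u_1,\dots,u_k$ be the distinct linear forms on $L$, up to sign, given by the coordinates of $\ZZ^\delta$. Suppose that $u_j$ occurs $m_j$ times among the coordinates of $v\in L$, and $m'_j$ times among those of $\phi(v)$. By Steps 1--3, this accounts for all coordinates of $\phi(v)$. So $\sum_j(m_j-m_j')u_j(v)u_j(w)=0$ for all $v,w\in L$, and we must show $m_j=m'_j$.

This is clear for a coordinate which is the whole intersection of the supports of two vectors of $L$. Pairs and triangles provide two such vectors if the class of the coordinate has multiplicity at least three, or has multiplicity two and lies in a triple, or has multiplicity one and lies in two triples. If $\Phi=\{\pm\alpha\}$ and $n_\alpha=2$, then $k=1$ and the claim is clear. Each remaining $u_j$ kills the pairs and is supported on a single triple up to sign, which determines it. For these, take $v=w$ to be a triangle over that triple.
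\end{proof}

\subsection{The exceptional cases}

\begin{prop}\label{exceptional}
If $f$ and $f'$ are exceptional and $L$ is isometric to $L'$, then $R\cong R'$.
\end{prop}

\begin{proof}
Grade $\ZZ^n$ by $\ZZ/2$, making the given basis odd. In each case there are $n$ even positive classes, and the multiplicities of the odd positive classes add up to four. Moreover the grading is not the reduction of a homomorphism $\ZZ^n\to\ZZ$ with values in $\{0,\pm1\}$ on $\Phi$. Since $\Delta_J$ is even, the induced grading of $\Delta$ has no such lift either.

We use the standard list of $\ZZ/2$-gradings of root systems. In type $A$ every grading has such a lift. In types $E_6,E_7,E_8$, a nontrivial grading has at least $16,27,56$ odd positive roots respectively, whereas Lemma \ref{orders} allows at most $12,16,24$. In type $D_m$, a grading with no such lift has $2k(m-k)$ odd positive roots for some $2\le k\le m-2$, and Lemma \ref{orders} allows at most eight. So $\Delta=D_4$, the odd roots have order exactly $1/2$, and the four even positive roots are orthogonal.

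A root $\rho\in J$ has order $1/2$, because $X$ is smooth and has local equation $uv=w^2-\rho^2$ at the corresponding point of $X_0$. Each of the other $n$ even positive roots is the only lift of its class $\beta$, so it has order $n_\beta$.

Write $W=z^2+g(x,y,t)$ with $g=g_\Delta(x,y;h(t))$, and put $h(t)=t^{1/2}\lambda(t)$. By weighted homogeneity,
\[
g(tx,ty,t)=t^3g_\Delta(x,y;\lambda(t)).
\]
So the tangent cone of $g$ is the plane cubic with affine part $g_\Delta(x,y;\lambda(0))=0$. It is smooth at infinity. Its singularities are $n$ nodes, one for each even positive class $\beta$. At such a node, the blow-up of $\{g=0\}$ at the origin has equation $uv=t^{2n_\beta-1}$.

By Arnold's classification \cite[\S\S15--16]{AGV}, an isolated singularity in three variables whose tangent cone is a nodal cubic is contact equivalent to $xyt+x^{p_1}+y^{p_2}+t^{p_3}$ with all $p_i\ge3$. The nodes correspond to the $p_i>3$, and the blow-up there is $uv=t^{p_i-3}$. So the $p_i$ are the numbers $2n_\beta+2$ for the even positive classes, together with $3-n$ copies of $3$.

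Finally, the sublattice spanned by the pairs has corank $|\Phi^+|-n$ in $L$, which is $1,2,4$ in the three cases. So $L$ determines the case. The root system of pairs then determines the multiplicities of the even classes, and hence the $p_i$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Write $A=\Ac$ and $B=\Bc$. Let ${}_BM_A$ be projective on either side and induce a stable equivalence. Both algebras are indecomposable, since central idempotents lift and the algebra in Proposition \ref{centre} is local. If one of them is semisimple, then both equal $\CC$, and we take $M=\CC$. Otherwise neither has a simple projective module. The following lemma is standard.

\begin{lemma}\label{unit}
The maps $B\to\End_{A^{\rm op}}(M)$ and $A\to\End_B(M)^{\rm op}$ are injective, and their cokernels are projective bimodules.
\end{lemma}

\begin{proof}
We may assume that the algebras are not semisimple. As they are symmetric, $M^*\otimes_B-$ is both left and right adjoint to $M\otimes_A-$. The first map is the unit $B\to M\otimes_AM^*$, so it induces a stable isomorphism on every module. On a simple module $V$ it is therefore injective. Hence it is split injective as a map of right modules, and its cokernel $Q$ has $Q\otimes_BV$ projective. So $V'\otimes^L_BQ\otimes^L_BV$ lies in degree zero for all simple $V,V'$. This means that $Q$ is a projective bimodule. The second map is treated in the same way.
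\end{proof}

\begin{lemma}\label{lift}
After adding dummy parameters, the bases of $\cA$ and $\cB$ can be identified in such a way that $M$ lifts to an $O$-free $\cB$-$\cA$-bimodule $\cM$.
\end{lemma}

\begin{proof}
Let $C'\to C$ be a small extension of Artinian local algebras, with one-dimensional kernel. Let $(A_C,B_C,M_C)$ be a flat deformation of $(A,B,M)$. We claim that every lift $A_{C'}$ extends to a lift of all three.

The projective $A_C$-module $M_C$ lifts to a projective $A_{C'}$-module. Its endomorphism algebra is a flat lift of $\End(M_C)$. Choose a $C'$-free summand of it which lifts $B_C$ and contains $1$. The failure of this summand to be a subalgebra is a Hochschild 2-cocycle of $B$ with values in $Q=\End_{A^{\rm op}}(M)/B$. Changing the summand changes the cocycle by a coboundary. By Lemma \ref{unit}, $Q$ is a projective, hence injective, bimodule. So $HH^2(B,Q)=0$, and the claim follows. The same holds with $A$ and $B$ exchanged.

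In particular, the finite dimensional space of first order deformations of $(A,B,M)$ surjects onto both $HH^2(A,A)$ and $HH^2(B,B)$. By Proposition \ref{versal}, after adding dummy parameters we can lift the Kodaira--Spencer map of $\cA$ to a surjection onto this space. Lifting order by order gives $(\cA,\cB^\sharp,\cM)$ over $O$, with $\cB^\sharp$ versal. Add parameters so that $\cB^\sharp$ and $\cB$ have bases of the same dimension. Being both versal, they then differ by an isomorphism of the bases.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
If $R\cong R'$, then $A$ and $B$ are derived equivalent \cite{Aug}, hence stably equivalent of Morita type \cite{Ric}.

Conversely, take $\cM$ as in Lemma \ref{lift}. It is projective on either side, and Lemma \ref{unit} remains true for it by flatness. Let $\Bbbk$ be an algebraic closure of the fraction field of $O$. Let $V_i$ and $V'_j$ be the simple modules of $\cA_\Bbbk$ and $\cB_\Bbbk$, with characters $\chi_i$ and $\chi'_j$. Define the integer matrix $m$ of $\cM$ by
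\[
\cM_\Bbbk=\bigoplus_{i,j}(V'_j\otimes V_i^*)^{\oplus m_{ji}}.
\]
Let $d_k=(\dim e_kV_i)_i\in\ZZ^\delta$ be the class of the projective module $\cA e_k$, and define $d'_l$ in the same way. By Lemma \ref{order}, $L$ and $L'$ are the orthogonal complements of the $d_k$ and of the $d'_l$.

Since $\cM$ is projective on either side, $md_k$ lies in the span of the $d'_l$, and $m^{\rm t}d'_l$ lies in the span of the $d_k$. So $mL\subset L'$ and $m^{\rm t}L'\subset L$. By Lemma \ref{unit}, $m^{\rm t}m-1$ is a sum of matrices $d_kd_l^{\rm t}$, and similarly for $mm^{\rm t}-1$. Hence $m$ restricts to an isometry $L\to L'$, with inverse $m^{\rm t}$.

If both contractions are exceptional, Proposition \ref{exceptional} finishes the proof. Otherwise Proposition \ref{rigid}, applied to this isometry or to its inverse, gives a signed permutation matrix $\sigma$ which agrees with $m$ on $L$. Then $\sigma-m$ kills $L$ and its transpose kills $L'$. So $\sigma-m$ is a rational combination of the matrices $d'_ld_k^{\rm t}$, which are the matrices of the bimodules $\cB e_l\otimes_Oe_k\cA$.

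Put $\mathcal T=\{(\chi_i(a))_i:a\in\cA\}\subset\Bbbk^\delta$, and define $\mathcal T'$ in the same way. For $a\in\cA$, right multiplication by $a$ is an endomorphism of the projective $\cB$-module $\cM$. Its Hattori--Stallings trace is represented by some $a'\in\cB$, and $\chi_j'(a')=\sum_im_{ji}\chi_i(a)$. So $m\mathcal T\subset\mathcal T'$. The same argument applies to the matrices $d'_ld_k^{\rm t}$, and in the opposite direction to all the transposes. Therefore $\sigma\mathcal T=\mathcal T'$.

Inside $Z(\cA_\Bbbk)=\Bbbk^\delta$ we have
\[
Z(\cA)=\{z:z\mathcal T\subset\mathcal T\}.
\]
Indeed, the symmetrizing form $\tau$ of $\cA$ is a linear combination of the $\chi_i$. So $z\mathcal T\subset\mathcal T$ implies $\tau(z\cA)\subset O$, and hence $z\in\cA$. The other inclusion is clear. It follows that the permutation underlying $\sigma$ gives an isomorphism of $O$-algebras $Z(\cA)\cong Z(\cB)$. By Proposition \ref{reconstruct}, $R\cong R'$.
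\end{proof}

\section{A counterexample for triangle equivalences}\label{sec:counter}

We will find a central element of a contraction algebra which acts as zero on the stable category, and use it to move the coefficient field.

Let $r=25$ and $\ell_i=y-a_ix$. Let $\Gamma$ be the algebra of matrices over $\CC[x,y]$, indexed by $0,\dots,r$, whose $(j,k)$ entry is divisible by $\ell_{k+1}\cdots\ell_j$ when $j>k$. Let $e_j$ be the diagonal idempotents, and put $\fa_0=\Gamma e_0\Gamma$ and $\fa_r=\Gamma e_r\Gamma$.

Blowing up the ideals $(u,\ell_1\cdots\ell_j)$ gives a small resolution of $uv=\ell_1\cdots\ell_r$. By Kn\"orrer periodicity, its contraction algebra is the stable endomorphism algebra of $\bigoplus_j\CC[[x,y]]/(\ell_1\cdots\ell_j)$ over the curve $\ell_1\cdots\ell_r=0$ (see \cite{BIKR,IW}). That is,
\[
A=\Gamma/(\fa_0+\fa_r),\qquad e_jAe_k\cong e_kAe_j\cong\CC[[x,y]]/(\ell_1\cdots\ell_j,\ \ell_{k+1}\cdots\ell_r)\quad(j\le k).
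\]
With matrices over $\CC[[x,y]]$, the same description holds for any distinct smooth branches $\ell_i$.

Modulo $\ell_i$, the elements of $\Gamma$ are block triangular, with blocks $\{0,\dots,i-1\}$ and $\{i,\dots,r\}$. The ideal $\fa_r$ vanishes on the first diagonal block, and $\fa_0$ vanishes on the second. Let $\nu_i:\Gamma\to\CC[x,y]/(\ell_i)=\CC[x]$ be the trace of the second block. Writing $[x^d]$ for the coefficient of $x^d$, put
\[
\tau(h)=\sum_{i=1}^rc_i\,[x^{r-2}]\,\nu_i(h),\qquad c_i=\prod_{j\ne i}(a_i-a_j)^{-1}.
\]
We have $\sum_ic_iq(a_i)=0$ for every polynomial $q$ of degree at most $r-2$. So the trace form $\tau$ kills $\fa_r$ as well as $\fa_0$. Up to sign, the pairing which it induces between $e_jAe_k$ and $e_kAe_j$ is the Grothendieck residue pairing of the complete intersection above. So $\tau$ is a symmetrizing form on $A$.

\begin{lemma}\label{nilpotent}
Put $z=x^{r-4}$. If $h$ is a square matrix over $A$ with $h^2=0$, then $\tau(z\tr h)=0$.
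\end{lemma}

\begin{proof}
The argument is a convergent form of Milnor's patching construction. Lift $h$ to a matrix over $\Gamma$, and write $h^2=g_0+g_r$ with entries in $\fa_0$ and $\fa_r$ respectively. It suffices to find $q\in\CC[x,y]$ with
\begin{equation}\label{interpolate}
[x^2]\,\nu_i(\tr h)=[x^2]\,q(x,a_ix)\quad\text{for all }i,
\end{equation}
since the right side is a polynomial of degree at most two in $a_i$.

Grade $\Gamma$ by giving degree $2d+k-j$ to a form of degree $d$ in position $(j,k)$. The generator of $e_j\Gamma e_k$ has degree $|j-k|$. The elements of $e_j(\fa_0\cap\fa_r)e_k$ are multiples of it by a product of $r-|j-k|$ of the $\ell_i$. So $\fa_0\cap\fa_r$ lies in degrees at least $r$.

Introduce variables $s$ and $T$. For a matrix $g$ over $\Gamma$, let $g(s)$ be obtained by multiplying its part of degree $d$ by $s^d$. Over $\Gamma[T][[s]][s^{-1}]$ put
\[
U=s^{-4}T\,h(s),\quad G=s^{-8}T^2g_0(s),\quad
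c=\begin{pmatrix}1-U\\U^2\end{pmatrix},\quad
\tilde e=\begin{pmatrix}1-G&1-U\\G(1+U)&G\end{pmatrix}.
\]
Modulo $\fa_0$, the matrix $\tilde e$ is a projection onto the first summand, and $\tilde ec$ is the map $(1-U)(1+U^2)$ into that summand. Modulo $\fa_r$ we have $G=U^2$, so $\tilde e=c\cdot(1+U,\,1)$, while $(1+U,\,1)\cdot c=1$. Thus modulo $\fa_r$ the matrix $\tilde e$ is again idempotent, and $c$ is an isomorphism onto its image.

So $\kappa=\tilde e^2-\tilde e$ has entries in $\fa_0\cap\fa_r$. Its terms of degree $d$ carry factors $s^{d-4k}T^k$ with $k\le6$. Since $d\ge25$, only positive powers of $s$ occur in $\kappa$. Hence
\[
e=\tfrac12+(\tilde e-\tfrac12)(1+4\kappa)^{-1/2}
\]
converges. It is an idempotent, congruent to $\tilde e$ modulo both $\fa_0$ and $\fa_r$.

Now regard all these as matrices over $\mathbb T=\CC[x,y,T][[s]][s^{-1}]$. This is a Tate algebra over $\CC((s))$, so it is factorial \cite[5.2.6]{BGR}. The image of $e$ is a projective $\mathbb T$-module, and its determinant is therefore free. The map $ec$ goes from a free module to this image, and it is an isomorphism at $T=0$. So it has a determinant $\vartheta\in\mathbb T$, and $\vartheta|_{T=0}$ is a unit.

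Modulo $\ell_i$, we compute $\vartheta$ block by block. On the first block $ec$ is an isomorphism. So $\vartheta$ is a unit of $\mathbb T/(\ell_i)$ times the determinant of the second block of $(1-U)(1+U^2)$. Every unit of $\mathbb T/(\ell_i)$ has the form $\lambda s^k(1+sw)$ with $\lambda\in\CC^*$ and $w\in\CC[x,T][[s]]$. Therefore
\[
-\frac{\partial_T\vartheta}{\vartheta}\Big|_{T=0,\ y=a_ix}\equiv s^{-4}\,\nu_i(\tr h)(s^2x)\pmod{s\,\CC[x][[s]]}.
\]
The coefficient of $s^0$ in $-(\partial_T\vartheta/\vartheta)|_{T=0}$ is a polynomial $q$ satisfying \eqref{interpolate}.
\end{proof}

\begin{lemma}\label{ghost}
For every finite dimensional $A$-module $V$, multiplication by $z$ on $V$ factors through a projective module.
\end{lemma}

\begin{proof}
Let $\pi:A^m\to V$ be a surjection. Since $A$ is symmetric, the pairing $(\alpha,\beta)\mapsto\tau(\tr\beta\alpha)$ between $\Hom(A^m,V)$ and $\Hom(V,A^m)$ is perfect. The orthogonal complement of $\{\pi\gamma\pi:\gamma\in\Hom(V,A^m)\}$ consists of the $\beta$ with $\pi\beta=0$. For such $\beta$ we have $(\beta\pi)^2=0$, so $\beta$ is orthogonal to $z\pi$ by Lemma \ref{nilpotent}. Hence $z\pi=\pi\gamma\pi$ for some $\gamma$, and $z=\pi\gamma$ on $V$.
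\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{counter}]
Choose a derivation $\partial$ of the field $\CC$ with $\partial a_1=1$, and let it act on the coefficients of $\CC[[x,y]]$. Then $\Theta=\exp(z\partial)$ is a ring automorphism, which is not $\CC$-linear. It fixes $\ell_2,\dots,\ell_r$ and sends $\ell_1$ to $\ell_1-x^{r-3}$. So it induces a ring isomorphism from $A$ to the contraction algebra $B$ of the second singularity.

Restriction along this isomorphism is a triangle equivalence $\underline{\rm mod}\,B\to\underline{\rm mod}\,A$. It sends multiplication by $\lambda\in\CC$ to multiplication by $\Theta^{-1}(\lambda)\in\lambda+z\,\CC[[x,y]]$. By Lemma \ref{ghost}, this equals $\lambda$ in the stable category. So the equivalence is $\CC$-linear.

It remains to compare $g=\ell_1\cdots\ell_r$ and $g'=g-w$, where $w=x^{r-3}\ell_2\cdots\ell_r$. Both have Milnor number $(r-1)^2$, and this is also the Tjurina number of $g$. Suppose that it is the Tjurina number of $g'$, so that $g'\in(g'_x,g'_y)$. Since $xg'_x+yg'_y-rg'=-(r-4)w$, we get $w\in(g'_x,g'_y)$. The leading forms $g_x,g_y$ are a regular sequence, so $w=q_1g_x+q_2g_y$ with $q_1,q_2$ homogeneous of degree $r-3$. Evaluate at the points $(1,a_i)$. We find that the polynomial $q_2(1,a)-a\,q_1(1,a)$ equals $1$ at $a_1$ and vanishes at $a_2,\dots,a_r$. This is impossible, because its degree is at most $r-2$.
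\end{proof}

\begin{remark}
The two local rings in Theorem \ref{counter} are not isomorphic as $\CC$-algebras, but they are isomorphic as abstract rings. We do not know whether an equivalence of the stable categories always forces an isomorphism of abstract rings.
\end{remark}

\end{document}
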